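\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PII}{\mathcal{P}_{\mathrm{II}}}
\newcommand{\gep}{\varepsilon}
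\newcommand{\gc}{\gamma_c}
\newcommand{\uU}{\underline{U}}
\newcommand{\Ent}{\mathrm{Ent}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\tilde}{\widetilde}

\title{Convergence for Complex Gaussian Multiplicative Chaos in phase II}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Gaussian field on a domain of $\bbR^d$ with covariance $\log\frac1{|x-y|}+L(x,y)$. We study the complex Gaussian Multiplicative Chaos (GMC) $e^{\gamma X}\dd x$ for $\gamma$ in
$$\PII:=\{\alpha+i\beta \ :\ \alpha>\sqrt{d/2}\ ;\ \alpha+|\beta|>\sqrt{2d}\},$$
the region of the phase diagram in which convergence had remained a conjecture. We prove that the mollified chaos, suitably rescaled, converges in law for every $\gamma\in\PII$, every mollifier and every continuous $L$. The limit is a non-trivial compensated sum of Poisson atoms whose intensity is given by the critical GMC. Conditionally on $X$, it is stable with the complex index $\sqrt{2d}/\gamma$. The convergence holds jointly with $X$, in local Sobolev spaces, and locally uniformly in $\gamma$. We also show that, in contrast with the other phases, the dependence on the mollifier cannot in general be absorbed in the normalization.
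\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cD\subset\bbR^d$ be a domain, with $d\ge1$, and let $X=(\langle X,\rho\rangle)_{\rho\in C_c(\cD)}$ be a centered Gaussian field whose covariance is a positive definite kernel of the form
\begin{equation}\label{kernel}
K(x,y)=\log\frac1{|x-y|}+L(x,y).
\end{equation}
Our only assumption is that $L$ is continuous on $\cD^2$. We write $L(x):=L(x,x)$. The complex GMC with parameter $\gamma=\alpha+i\beta$ is the formal object $e^{\gamma X(x)}\dd x$. As $X$ has no pointwise values, one has to regularize it and to ask whether the exponential converges, after rescaling, when the regularization is removed. This paper answers the question in the frozen phase, where the integral is governed by the extreme values of the field.

\subsection{The mollified chaos}

A \emph{mollifier} is a real function $\theta\in C_c^\infty(\bbR^d)$ with integral one, supported in the closed ball $B(0,1)$. We set $\theta_\gep:=\gep^{-d}\theta(\cdot/\gep)$. Throughout the paper $\gep$ and $t$ are related by $\gep=e^{-t}$. For $f$ bounded, complex valued and compactly supported in $\cD$, and $t$ large, we define
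\begin{equation}\label{defM}
X_t(x):=\langle X,\theta_\gep(x-\cdot)\rangle,\qquad
M^\gamma_\gep(f):=\int f(x)e^{\gamma X_t(x)-\frac{\gamma^2}2\bbE[X_t(x)^2]}\dd x,
\end{equation}
using a continuous version of $X_t$. With $\ell_\theta:=\iint\log\frac1{|x-y|}\theta(x)\theta(y)\dd x\dd y$ we have, locally uniformly in $x$,
\begin{equation}\label{variance}
\bbE[X_t(x)^2]=t+\ell_\theta+L(x)+o(1).
\end{equation}

\subsection{The phase diagram and earlier results}

We set $\gc:=\sqrt{2d}$. Since $-X$ has the law of $X$, we only consider $\alpha\ge0$.

\subsubsection*{Real parameters}
For $\gamma\in[0,\gc)$, $M_\gep^\gamma$ converges in probability \cite{Kah,Ber}. For $\gamma=\gc$ this remains true after multiplication by $\sqrt{\log(1/\gep)}$ \cite{DRSV1,DRSV2,JS,JSW,Lcrit}. For $\gamma>\gc$, Madaule, Rhodes and Vargas \cite{MRV16} proved convergence in law to a purely atomic measure, for the martingale approximation of a star-scale invariant field. Bertacco and Hairer \cite{BH1,BH2} extended this to mollified fields, and showed that the mollifier only affects the limit through a multiplicative constant. They assume that $L\in H^s_{\mathrm{loc}}(\cD^2)$ for some $s>d$, that the moments of $\theta$ of order $1,\dots,d-1$ vanish, and that $|\hat\theta|$ has a local maximum at the origin.

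\subsubsection*{Complex parameters}
The diagram, which goes back to \cite{DES}, consists of three open regions:
\begin{equation}\label{phases}
\begin{split}
\cP_{\mathrm I}&:=\{\alpha^2+\beta^2<d\}\cup\{\alpha>\gc/2\ ;\ \alpha+|\beta|<\gc\},\\
\PII&:=\{\alpha>\gc/2\ ;\ \alpha+|\beta|>\gc\},\\
\cP_{\mathrm{III}}&:=\{\alpha<\gc/2\ ;\ \alpha^2+\beta^2>d\}.
\end{split}
\end{equation}
When $L\in H^s_{\mathrm{loc}}(\cD^2)$ with $s>d$, the behavior of $M_\gep^\gamma$ is known everywhere outside $\PII$. Convergence in probability holds in $\cP_{\mathrm I}$ \cite{JSW,L1}. In $\cP_{\mathrm{III}}$ and on the I/III boundary, the rescaled chaos converges in law to a white noise with random intensity \cite{L3}. Lacoin \cite{Lb} treated the I/II and II/III boundaries and the triple points, and left $\PII$ as the last open case, with the conjecture that the limit there is purely atomic and holds only in law.

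A conjecture of this kind was made in \cite{LRV} for a model with independent real and imaginary parts. Its analogues are theorems for the random energy model \cite{KK} and for branching Brownian motion \cite{MRV15,HK}. For the GMC we are not aware of a convergence result at any non-real point of $\PII$.

\subsubsection*{The present contribution}
We prove convergence in the whole of $\PII$. Together with the results above, this gives a limit theorem for every $\gamma\in\bbC$ for the kernels considered in \cite{Lb}. Our proof needs no regularity of $L$ and no moment condition on $\theta$, so the result also improves on \cite{BH2} when $\gamma$ is real. Finally, in all previously known cases the limit is independent of $\theta$ up to a constant factor. We show that this fails in $\PII$.

\section{Main results}

\subsection{The limiting object}

\subsubsection*{Critical GMC}
The constructions of the critical chaos quoted above require more than the continuity of $L$. We need the following extension.

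\begin{proposition}\label{critical}
There is a locally finite random measure $M'$ on $\cD$, with full support almost surely, such that for every nonnegative mollifier and every $f\in C_c(\cD)$
$$\lim_{\gep\to0}\sqrt{\tfrac\pi2\log(1/\gep)}\,M^{\gc}_\gep(f)=M'(f)\quad\text{in probability.}$$
\end{proposition}

\noindent We set $\mu(\dd x):=e^{dL(x)}M'(\dd x)$.

\subsubsection*{Stable noise with a complex index}
Let $\gamma\in\PII$, let $\sigma$ be a finite measure on the unit circle of $\bbC$, and let $\nu$ be a locally finite measure on $\cD$. Consider a Poisson process $(x_j,u_j,\omega_j)_j$ with intensity $\nu(\dd x)\otimes e^{-\gc u}\dd u\otimes\sigma(\dd\omega)$, where $u\in\bbR$. For $f$ bounded with compact support, set
\begin{equation}\label{defS}
\cS^{\gamma,\sigma}_\nu(f):=\lim_{A\to\infty}\Bigg(\sum_{j\,:\,u_j>-A}f(x_j)e^{\gamma u_j}\omega_j-\frac{e^{(\gc-\gamma)A}}{\gc-\gamma}\,\nu(f)\int\omega\,\sigma(\dd\omega)\Bigg).
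\end{equation}
Each sum has finitely many terms. The expression in brackets, minus its value at $A=0$, is a martingale in $A$, bounded in $L^2$ because $2\alpha>\gc$. Hence the limit exists almost surely, and it is continuous in probability as a function of $f$, for the uniform norm on a fixed compact set. When $\alpha>\gc$ the series converges absolutely and the compensating term tends to zero. Shifting the $u_j$ shows that for $c>0$
\begin{equation}\label{scalingS}
\cS^{\gamma,\sigma}_{c\nu}\stackrel{\mathrm{law}}{=}c^{\gamma/\gc}\cS^{\gamma,\sigma}_\nu .
\end{equation}
The same compensation defines the Poisson zeta function of \cite{KK}, and laws with similar invariance properties occur in \cite{IKM}. When $\nu=\mu$, the Poisson process is sampled conditionally on $X$, on an extended probability space.

\subsection{Convergence in phase II}

The normalization is
\begin{equation}\label{defv}
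v(\gep,\theta,\gamma):=e^{-\gamma^2\ell_\theta/2}\,\gep^{(\gamma-\gc)^2/2}\,\big(\log(1/\gep)\big)^{-\frac{3\gamma}{2\gc}} .
\end{equation}
Joint convergence with $X$ always means joint convergence with any finite family $(\langle X,\rho_i\rangle)_i$.

\begin{theorem}\label{main}
For every mollifier $\theta$ and every $\gamma\in\PII$ there is a finite nonzero measure $\sigma=\sigma_{d,\theta,\gamma}$ on the unit circle with the following property. For every field $X$ with covariance \eqref{kernel} and $L$ continuous,
\begin{equation}\label{mainconv}
\left(X,\frac{M^\gamma_\gep}{v(\gep,\theta,\gamma)}\right)\stackrel{\gep\to0}{\Longrightarrow}(X,\mathfrak M^\gamma),\qquad\text{where}\quad\mathfrak M^\gamma(f):=\cS^{\gamma,\sigma}_\mu\big(e^{-\gamma^2L/2}f\big).
\end{equation}
The convergence holds for the finite dimensional marginals indexed by $C_c(\cD)$, and in $H^{-u}_{\mathrm{loc}}(\cD)$ for every $u>d/2$.
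\end{theorem}

\begin{rem}
Since $\sigma\ne0$ and $\mu$ has full support, $\mathfrak M^\gamma(f)$ is not a function of $X$ when $f\in C_c(\cD)$ is nonzero. The convergence therefore does not hold in probability.
\end{rem}

It is convenient to drop the variance term from \eqref{defM}. We set
\begin{equation}\label{defZ}
m_t:=\gc t-\frac3{2\gc}\log(1+t),\qquad H_t:=X_t-m_t,\qquad Z^\gamma_t(f):=e^{dt}\int f(x)e^{\gamma H_t(x)}\dd x.
\end{equation}
By \eqref{variance}, there are deterministic functions $e_t$ such that
\begin{equation}\label{MZ}
M^\gamma_\gep(f)/v(\gep,\theta,\gamma)=Z_t^\gamma(e_tf),\qquad e_t\to e^{-\gamma^2L/2}\ \text{ locally uniformly.}
\end{equation}
Let $\cH$ be the space of holomorphic functions on $\PII$, with the topology of locally uniform convergence. We write $Z_t(f)\in\cH$ for the function $\gamma\mapsto Z^\gamma_t(f)$. \emph{Dyadic cubes} are taken half-open and with closure in $\cD$. A \emph{step function} is a finite linear combination of their indicators.

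\begin{theorem}\label{holo}
There is a random element $S_\theta$ of $\cH$, whose law depends only on $d$ and $\theta$, such that for disjoint dyadic cubes $Q_1,\dots,Q_n$
\begin{equation}\label{holoconv}
\big(X,(Z_t(\ind_{Q_l}))_{l=1}^n\big)\stackrel{t\to\infty}{\Longrightarrow}\Big(X,\big(\gamma\mapsto\mu(Q_l)^{\gamma/\gc}S_l(\gamma)\big)_{l=1}^n\Big),
\end{equation}
where the $S_l$ are independent copies of $S_\theta$, independent of $X$. We have $\bbP[S_\theta(\gamma)=0]=0$ for every $\gamma\in\PII$. For $c_1,c_2>0$, as elements of $\cH$,
\begin{equation}\label{stable}
c_1^{\gamma/\gc}S_1(\gamma)+c_2^{\gamma/\gc}S_2(\gamma)\stackrel{\mathrm{law}}{=}(c_1+c_2)^{\gamma/\gc}S_\theta(\gamma).
\end{equation}
Moreover $Z_t(f)$ converges in law in $\cH$, jointly with $X$, for every $f\in C_c(\cD)$.
\end{theorem}

\subsection{Dependence on the mollifier}

We will see that $S_\theta(\gamma)$ has the law of $\cS^{\gamma,\sigma}_\nu(\ind_Q)$ when $\nu(Q)=1$. For real $\gamma$ it is a positive stable variable, so its law is determined up to a constant factor. This is no longer so off the real axis.

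\begin{theorem}\label{nonuniv}
For every $a>\gc$ there are two nonnegative mollifiers $\theta,\theta'$ and $\beta_0>0$ with the following property. If $\gamma=a+i\beta$ and $0<|\beta|<\beta_0$, there is no $c\in\bbC$ such that $S_{\theta'}(\gamma)$ and $cS_\theta(\gamma)$ have the same law.
\end{theorem}

\begin{rem}
We have no explicit formula for $\sigma$, and we do not know whether the conclusion of Theorem \ref{nonuniv} holds at every non-real point of $\PII$.
\end{rem}

\section{Reduction to real parameters}

\subsection{The two main ingredients}

The set $\PII$ is connected and contains $(\gc,\infty)$. It is thus enough to prove tightness in $\cH$, together with joint convergence at finitely many real parameters. Analyticity in $\gamma$ is a classical tool in the subcritical phase \cite{Big,JSW}. Here it allows us to identify the limit using positive measures only.

\begin{proposition}\label{real}
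Let $a_1,\dots,a_m>\gc$. There is a continuous function $\Phi:\bbR_+^m\to\bbR_+$, depending only on $d$, $\theta$ and $(a_j)$, which satisfies
\begin{equation}\label{hom}
\Phi\big((e^{a_ju}v_j)_j\big)=e^{\gc u}\Phi(v)\qquad\text{for all }u\in\bbR,
\end{equation}
and is such that, for every step function $f=(f_j)_{j=1}^m$ with values in $\bbR_+^m$ and every bounded random variable $\Theta$,
\begin{equation}\label{realconv}
\lim_{t\to\infty}\bbE\Big[\Theta\, e^{-\sum_jZ_t^{a_j}(f_j)}\Big]=\bbE\Big[\Theta\, e^{-\mu(\Phi\circ f)}\Big].
\end{equation}
\end{proposition}

From now on $\Lambda\subset\cD$ is a compact set, and $t_0\ge0$ is such that the closed $e^{-t_0}$-neighborhood of $\Lambda$ lies in $\cD$. For real $a$ we set $R_t^a:=Z_t^a(\ind_\Lambda)$.

\begin{proposition}\label{tight}
Each point of $\PII$ has a neighborhood $\cO$ for which there is a tight family of random variables $\Xi_t\ge1$ such that
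\begin{equation}\label{tightbound}
\bbE\big[\Xi_t^{-2}|Z_t^\gamma(f)|^2\big]\le\|f\|_\infty^2
\end{equation}
for all $t\ge t_0$, all $\gamma\in\cO$ and all bounded measurable $f$ supported in $\Lambda$.
\end{proposition}

\subsection{A star-scale invariant reference field}

Fix a positive definite function $\kappa\in C_c^\infty(\bbR^d)$ which is radial, radially nonincreasing and supported in $B(0,1)$, with $\kappa(0)=1$. Let $(Y_t(x))_{t\ge0,x\in\bbR^d}$ be the centered Gaussian field with
$$\bbE[Y_t(x)Y_s(y)]=\int_0^{t\wedge s}\kappa(e^u(x-y))\dd u,$$
in a version for which $Y_t(x)$ and $\nabla Y_t(x)$ are jointly continuous. Let $(\cF_t)$ be its filtration. The limit $Y:=\lim_tY_t$ has a covariance of the form \eqref{kernel}, with $L$ smooth and constant on the diagonal. Note that $Y_t$ is a martingale approximation, whereas $X_t$ is a mollification.

For each $x$, $Y_\cdot(x)$ is a Brownian motion. The field $((Y_{s+u}-Y_s)(e^{-s}\cdot))_{u\ge0}$ is a copy of $(Y_u)_{u\ge0}$ independent of $\cF_s$. In particular the increments after time $s$ have range of dependence $e^{-s}$. Since $\nabla\kappa(0)=0$,
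\begin{equation}\label{grad}
G_s(x):=e^{-s}\max_{u\le s}|\nabla Y_u(x)|\quad\text{is independent of }Y_\cdot(x).
\end{equation}
By Doob's inequality each moment of $G_s(x)$ is bounded in $s$. We use the following known results.

\begin{theorema}\label{known}
\leavevmode
\begin{itemize}
\item[(i)] \cite{DRSV1} Almost surely $\sup_{s\ge0,x\in\Lambda}(Y_s(x)-\gc s)<\infty$. For each $q\ge0$, the measures $(q+\gc r-Y_r(x))e^{\gc Y_r(x)-dr}\dd x$ converge vaguely, almost surely as $r\to\infty$, to a measure $D$ which has full support and does not depend on $q$.
\item[(ii)] \cite{DRSV2,JS,Lcrit} Proposition \ref{critical} holds for $X=Y$, and $M'$ is then a deterministic multiple of $D$.
\item[(iii)] \cite[Theorem A]{JSW} If $L$ is smooth, then on any relatively compact subdomain $X$ and $Y$ can be coupled so that $X-Y$ is almost surely a continuous function.
\item[(iv)] \cite[Theorem 1.1]{Aco} Let $(V_t)$ be centered Gaussian fields on $[0,1]^d$ with covariance $\min(t,\log\frac1{|x-y|})+O(1)$, such that $\bbE[(V_t(x)-V_t(y))^2]\le Ce^t|x-y|$ when $|x-y|\le e^{-t}$. Then $\max V_t-m_t$ is tight as $t\to\infty$.
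\end{itemize}
\end{theorema}

By stationarity, $D$ almost surely gives no mass to the boundary of a given cube.

\subsection{A barrier and a moment bound}\label{barrier}

For $t$ large, $q\ge0$ and $s\in[0,t]$, we set
$$b:=\frac{m_t}t,\qquad U_s(x):=q+bs-Y_s(x),\qquad\uU_s(x):=\min_{u\le s}U_u(x),$$
and $w(s):=e^{\gc(m_s-bs)}=(1+t)^{\frac{3s}{2t}}(1+s)^{-3/2}$. Then $b\uparrow\gc$ as $t\to\infty$, and
\begin{equation}\label{wbound}
w(s)\le1,\qquad w(s)w(t-s)\le C\big(1+s\wedge(t-s)\big)^{-3/2}.
\end{equation}
Under $P_y$, let $U$ be a Brownian motion with drift $b$ started from $y\ge 0$. By the reflection principle, for $z>0$,
\begin{equation}\label{killed}
P_y[U_s\in\dd z,\ \uU_s>0]=e^{b(z-y)-\frac{b^2s}2}\,\frac{e^{-(z-y)^2/2s}}{\sqrt{2\pi s}}\big(1-e^{-2yz/s}\big)\dd z.
\end{equation}
We have $e^{(d-b^2/2)s}\le(1+t)^{\frac{3s}{2t}}$ and $e^{(d-b^2/2)t}\sim t^{3/2}$. Hence for $a>\gc$
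\begin{equation}\label{ballot}
e^{ds}E_y\big[e^{-aU_s};\ \uU_s>0\big]\le C_a\,w(s)(1+y)e^{-by}.
\end{equation}
For $s\ge1$ this follows from $1-e^{-u}\le u$. For $s\le1$ one bounds $e^{-aU_s}$ by $e^{-bU_s}$.

\begin{lemma}\label{moments}
For $a>\gc$ and $0<p<\gc/a$,
\begin{gather}
\sup_{t\ge0}\bbE\Big[\Big(e^{dt}\int_\Lambda e^{a(Y_t-m_t)}\dd x\Big)^p\Big]<\infty,\label{mom1}\\
\lim_{q\to\infty}\limsup_{t\to\infty}\bbE\Big[\Big(e^{dt}\int_\Lambda e^{a(Y_t-m_t)}\ind_{\{\uU_t\le0\}}\dd x\Big)^p\Big]=0.\label{mom2}
\end{gather}
\end{lemma}

By Lemma \ref{interpol}(ii), the bound \eqref{mom1} also holds for any continuous centered Gaussian fields whose covariances differ from those of $Y_t$ by $O(1)$. In view of Lemma \ref{covar}(i), this gives
\begin{equation}\label{momR}
\sup_{t\ge t_0}\bbE[(R_t^a)^p]<\infty\qquad\text{for }a>\gc\text{ and }0<p<\gc/a.
\end{equation}

\begin{rem}\label{random}
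Once \eqref{realconv} is known for a given field, it extends to random test functions. More precisely, one may replace $f$ on the left by nonnegative random functions $f^t$, supported in $\Lambda$, which converge uniformly in probability to a random function $f$ that is a uniform limit of step functions. Indeed $|Z_t^a(f)-Z_t^a(f')|\le\|f-f'\|_\infty R_t^a$ and $\Phi$ is continuous. By \eqref{momR} it is thus enough to treat a random step function with countably many possible values, and the indicator of each value can be included in $\Theta$.
\end{rem}

\subsection{Organization of the paper}

\begin{itemize}
\item In Section \ref{secmain} we deduce Theorems \ref{main} and \ref{holo} from Propositions \ref{critical}, \ref{real} and \ref{tight}.
\item In Section \ref{sectight} we prove Proposition \ref{tight}. This is where the cancellations due to the phase are controlled.
\item In Section \ref{secreal} we prove Propositions \ref{critical} and \ref{real}.
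\item In Section \ref{secnonuniv} we prove Theorem \ref{nonuniv}.
\item Appendix \ref{apptools} collects standard tools, and Appendix \ref{appmom} contains the proof of Lemma \ref{moments}.
\end{itemize}

\subsubsection*{A comment on notation}
Constants $C$ may change from line to line and never depend on $t$. We set $Q_0:=[0,1)^d$. By \emph{subadditivity} we mean the inequality $(\sum_ix_i)^p\le\sum_ix_i^p$ for $x_i\ge0$ and $p\in(0,1)$.

\section{Proof of Theorems \ref{main} and \ref{holo}}\label{secmain}

\subsection{Convergence as a holomorphic function}

By \eqref{tightbound} and the mean value inequality, for every compact $\mathcal K\subset\cO$,
\begin{equation}\label{supbound}
\bbE\Big[\Xi_t^{-2}\sup_{\gamma\in\mathcal K}|Z^\gamma_t(f)|^2\Big]\le C\|f\|^2_\infty .
\end{equation}
By Montel's theorem, $Z_t(f)$ is tight in $\cH$. The evaluations at the rational points of $(\gc,\infty)$ are countably many continuous maps which separate the points of the Polish space $\cH$. They therefore generate its Borel $\sigma$-field, and a law on $\cH$ is determined by its marginals at real points.

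Let $\mathbf X$ be a vector made of the $\mu(Q_l)$ and of finitely many $\langle X,\rho_i\rangle$. Let $(\mathbf X,(Z_l)_l)$ be a subsequential limit in law of $(\mathbf X,(Z_t(\ind_{Q_l}))_l)$. By Proposition \ref{real}, for $v^1,\dots,v^n\in\bbR_+^m$,
$$\bbE\Big[e^{-\sum_{l,j}v^l_jZ_l(a_j)}\ \Big|\ \mathbf X\Big]=\prod_le^{-\mu(Q_l)\Phi(v^l)}.$$
As $\mu(Q_l)>0$, we may set $S_l(\gamma):=\mu(Q_l)^{-\gamma/\gc}Z_l(\gamma)$. By \eqref{hom}, the corresponding conditional Laplace transform of $(S_l)_l$ is $\prod_le^{-\Phi(v^l)}$. So the $S_l$ are i.i.d.\ and independent of $\mathbf X$, with a law that depends only on $d$ and $\theta$. This proves \eqref{holoconv}.

At real points both sides of \eqref{stable} have Laplace transform $e^{-(c_1+c_2)\Phi}$, which proves \eqref{stable}. Convergence for $f\in C_c(\cD)$ follows by uniform approximation with step functions, using \eqref{supbound}.

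\subsection{Identification of the limit}

Fix $\gamma\in\PII$. By \eqref{stable}, the laws of $c^{\gamma/\gc}S_\theta(\gamma)$, $c>0$, form a continuous convolution semigroup on $\bbC$. By uniqueness in the L\'evy--Khintchine formula, multiplication by $e^{\gamma s}$ multiplies both the Gaussian covariance and the L\'evy measure of $S_\theta(\gamma)$ by $e^{\gc s}$. It also multiplies the trace of the covariance by $e^{2\alpha s}$. As $2\alpha\ne\gc$, there is no Gaussian part.

Every $z\ne0$ can be written uniquely as $e^{\gamma u}\omega$ with $u\in\bbR$ and $|\omega|=1$. In these coordinates, the L\'evy measure multiplied by $e^{\gc u}$ is invariant under translations of $u$. So the L\'evy measure equals $e^{-\gc u}\dd u\,\sigma(\dd\omega)$ for a finite measure $\sigma$. Consequently $S_\theta(\gamma)$ has the law of $\cS_\nu^{\gamma,\sigma}(\ind_Q)+z_0$, where $\nu(Q)=1$ and $z_0\in\bbC$. Comparing \eqref{scalingS} with \eqref{stable} gives $c^{\gamma/\gc}z_0=cz_0$ for all $c>0$. Since $\gamma\ne\gc$, we get $z_0=0$.

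Thus \eqref{holoconv} says that $(X,Z_t^\gamma(f))\Rightarrow(X,\cS_\mu^{\gamma,\sigma}(f))$ for step functions $f$. By \eqref{tightbound}, \eqref{MZ} and uniform approximation, \eqref{mainconv} holds for each $f\in C_c(\cD)$. Finite dimensional marginals follow by linearity.

For $\rho\in C_c^\infty(\cD)$, apply \eqref{tightbound} to $f(x)=\rho(x)e_t(x)e^{ik\cdot x}$ and integrate over $k$ against $(1+|k|^2)^{-u'}\dd k$. This shows that the $H^{-u'}$ norm of $\rho M_\gep^\gamma/v(\gep,\theta,\gamma)$ is tight for every $u'>d/2$. By compact embedding we obtain tightness, and hence convergence, in $H^{-u}_{\mathrm{loc}}(\cD)$ for $u>u'$.

\subsection{The limit is non-trivial}

It remains to show that $\sigma\ne0$. The L\'evy measure is then infinite, so $S_\theta(\gamma)$ has no atom \cite[Theorem 27.4]{Sato}. As $\sigma$ does not depend on the field, we take $X=Y$. In microscopic coordinates,
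\begin{equation}\label{micro}
H_t(\gep x)=g_t(x)+\theta*\tilde Y(x),\qquad g_t(x):=(\theta_\gep*Y_t)(\gep x)-m_t,
\end{equation}
where $\tilde Y$ is a copy of $Y$ independent of $g_t$.

\begin{lemma}\label{regular}
Let $Q':=[-1,2)^d$ and $a>\gc$. The variables
$$\sup_{e^tQ_0}g_t\qquad\text{and}\qquad\int_{e^tQ'}e^{ag_t}\big(1+|\nabla g_t|^{2d}\big)\dd x$$
are tight as $t\to\infty$. This remains true if $\theta$ depends on $t$, with $\|\theta\|_{L^1}$ bounded.
\end{lemma}

\begin{proof}
The covariance of $Y_t(\gep\,\cdot)$ has first and second derivatives bounded uniformly in $t$. So Theorem \ref{known}(iv) applies to $\theta_\gep*Y_t$, which gives the first claim. For the same reason, the covariances of the fields $g_t\pm\partial_lg_t$ differ from that of $Y_t(\gep\,\cdot)$ by $O(1)$. The integrand is at most $C\sum_{l,\pm}e^{a(g_t\pm\partial_lg_t)}$, and the second claim follows from \eqref{mom1} and Lemma \ref{interpol}(ii).
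\end{proof}

Suppose that $\sigma=0$, so that $S_\theta(\gamma)=0$. With $\xi:=\theta*\tilde Y$ we then have
$$\int_{e^tQ'}e^{\gamma(g_t+\xi)}\dd x=Z_t^\gamma(\ind_{Q'})\to0\quad\text{in probability.}$$
Let $h$ be the covariance function of $\xi$. It is continuous, positive definite, nonzero and supported in $B(0,3)$. In particular $|h(x)|<h(0)$ for $x\neq0$.

Let $x_t$ be a maximizer of $g_t$ on the closure of $e^tQ_0$, chosen as a measurable function of $g_t$. Given $g_t$ and $s\in\bbR$, the law of $\xi+sh(\cdot-x_t)$ has a density with respect to that of $\xi$, whose second moment is $e^{s^2h(0)}$. So the integral above still tends to zero after this shift. Subtracting the two integrals gives
\begin{equation}\label{vanish}
\int\phi_t(x)\big(e^{s\gamma h(x)}-1\big)\dd x\to0\quad\text{in probability},\qquad\phi_t:=e^{\gamma(g_t+\xi)(x_t+\cdot)}.
\end{equation}

The field $\xi(x_t+\cdot)$ has the law of $\xi$. By Lemma \ref{regular} with $a=2d\alpha$ and Morrey's inequality \eqref{morrey}, $\phi_t$ is tight in $C(B(0,3))$. Any subsequential limit $\phi$ satisfies $\phi(0)\neq0$ almost surely, because $g_t(x_t)$ is tight. By \eqref{vanish}, almost surely $\int\phi\,(e^{s\gamma h}-1)=0$ for all rational $s$. Expanding in $s$ gives $\int\phi\,h^n=0$ for all $n\ge1$. But $h^{2n}/\int h^{2n}$ converges weakly to $\delta_0$, so $\phi(0)=0$. This contradiction completes the proof of Theorems \ref{main} and \ref{holo}. \qed

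\section{Proof of Proposition \ref{tight}}\label{sectight}

Fix $\gamma_0=\alpha_0+i\beta_0\in\PII$, and assume that $\|f\|_\infty\le1$. If $\alpha_0>\gc$, choose $\gc<a<\alpha_0<a'$. Near $\gamma_0$ we have $|Z_t^\gamma(f)|\le R_t^a+R_t^{a'}$, and \eqref{momR} concludes. We now assume that $\alpha_0\le\gc$.

A field with merely continuous $L$ need not come with a decomposition into independent scales, so we cannot extract cancellations by conditioning. Instead we use cutoffs which are holomorphic in a strip, and shift the field by a complex amount.

\subsection{Decomposition of the integral}

Set $\psi(z):=(z-\gc)^2/2=z^2/2-\gc z+d$ and $\lambda:=-\Re\psi(\gamma)$. At $\gamma_0$ we have $\lambda>0$ and $2\alpha>\gc$. We can thus choose $\tau>0$ and a bounded neighborhood $\cO$ of $\gamma_0$ such that, with
$$a_0:=\gc+\tau,\qquad a:=\gc+2\tau,\qquad\eta:=10\tau,\qquad\delta:=\tau^2/a,$$
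every $\gamma\in\cO$ satisfies
\begin{equation}\label{param}
a/2<\alpha<a\qquad\text{and}\qquad\lambda\ge(a-\alpha)\eta.
\end{equation}
Next fix $N$ such that $(N-a)\delta\ge d+1$ and $N\eta\ge d+a^2$. Let $\chi(z):=(1+e^{-Nz})^{-1}$. In the strip $|\Im z|<\pi/(2N)$ we have $\Re e^{-Nz}>0$. So $\chi$ is holomorphic there, and
\begin{equation}\label{chi}
1-\chi(z)=\chi(-z),\qquad|\chi(z)|\le e^{c\Re z}\quad\text{for every }c\in[0,N].
\end{equation}
With $n^*:=\lfloor t-t_0\rfloor$, we write
$$1=\chi_0+(1-\chi_{n^*})+\sum_{n=0}^{n^*-1}W_n,\qquad\chi_n:=\chi(H_{t-n}+\eta n),\qquad W_n:=\chi_{n+1}-\chi_n.$$
For a given $n<n^*$ we use the notation
$$s:=t-n,\qquad h_j:=H_{s+j},\qquad b_j:=\chi(\delta n-h_j),\qquad B_j:=b_1\cdots b_j,\qquad B_0:=1.$$
The factor $W_n$ selects the points whose height at scale $s$ is close to $-\eta n$. The factor $B_n$ is a soft barrier on the last $n$ scales.

\begin{lemma}\label{key}
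For $\gamma\in\cO$ and $0\le n<n^*$,
$$\bbE\Big[|Z_t^\gamma(fW_nB_n)|^2\,(1+R_{t-n}^{a_0})^{-2}\Big]\le Ce^{-4\tau^2n}.$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{tight} from Lemma \ref{key}]
The remaining terms are bounded by taking absolute values. By \eqref{chi}, $|Z_t^\gamma(f\chi_0)|\le R_t^a$. Next,
$$|Z_t^\gamma(f(1-\chi_{n^*}))|\le E_t:=e^{dt-N\eta n^*}\int_\Lambda(1+e^{aH_t})e^{-NH_{t-n^*}}\dd x,$$
and Cauchy--Schwarz gives $\bbE[E_t]\le Ce^{(d+a^2-N\eta)t}\le C$. Finally $|W_n|\le1$, $1-B_n\le\sum_j(1-b_j)$, and
$$e^{\alpha H_t}(1-b_j)\le e^{\alpha H_t+(N-\alpha)(h_j-\delta n)}\le e^{-(d+1)n}\big(e^{NH_t}+e^{Nh_j}\big).$$
Hence
$$\sum_{n<n^*}|Z_t^\gamma(fW_n(1-B_n))|\le E_t':=\sum_{n<n^*}e^{-n}\sum_{j=1}^n\big(R_t^N+R^N_{t-n+j}\big).$$
By \eqref{momR} and subadditivity, the variable
$$\Xi_t:=1+R_t^a+E_t+E'_t+\sum_{n<n^*}e^{-\tau^2n}\big(1+R^{a_0}_{t-n}\big)$$
has a moment of some positive order which is bounded in $t$. By Lemma \ref{key}, the $L^2$ norm of $Z_t^\gamma(f)/\Xi_t$ is at most $1+C\sum_ne^{\tau^2n}e^{-2\tau^2n}$. Multiplying $\Xi_t$ by a constant gives \eqref{tightbound}.
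\end{proof}

\subsection{Proof of Lemma \ref{key}}

Let $R:=R_s^{a_0}$. We write $\lesssim$ for an inequality which holds up to a factor $C(2+n)^C$. For $-1\le i\le j\le n$ we have
$$m_{s+j}-m_{s+i}=\gc(j-i)+O(\log(2+n)).$$
Given $x,y\in\Lambda$, let $i=i(x,y)$ be the smallest integer in $[0,n]$ such that $|x-y|\ge e^{-s-i}$, and let $i=n$ if there is none. By Lemma \ref{covar}(i), the following holds up to errors $O(1)$ in the covariances. The sequences $(X_{s+j}-X_s)_{0\le j\le n}$ at $x$ and at $y$ are standard Gaussian random walks, which coincide up to step $i$ and have independent increments afterwards, and they are uncorrelated with the field $X_s$.

\subsubsection*{Step 1: Expanding the barrier}
Following an idea of \cite{L1}, we expand according to the first scale after $i$ at which the barrier fails:
$$B_n=\sum_{j=i}^nT_j,\qquad T_i:=B_i,\qquad T_j:=-B_{j-1}(1-b_j)\quad\text{for }j>i.$$
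The expectation in the lemma is at most $\iint_{\Lambda^2}\sum_{j,j'=i}^n|J_{j,j'}(x,y)|\dd x\dd y$, where
$$J_{j,j'}(x,y):=e^{2dt}\,\bbE\Big[e^{\gamma h_n(x)+\bar\gamma h_n(y)}\,(W_nT_j)(x)\,(W_nT_{j'})(y)\,(1+R)^{-2}\Big].$$

\subsubsection*{Step 2: The complex shift}
Let $g$ be a large integer, let $s_j:=(s+j+g)\wedge t$, and set
$$\Gamma:=z_1(X_t-X_{s_j})(x)+z_2(X_t-X_{s_{j'}})(y),\qquad|z_1|,|z_2|<1+\sup_\cO|\gamma|.$$
The cutoffs and $R$ involve only the variables $X_{s+l}(x)$ for $l\le j$, $X_{s+l}(y)$ for $l\le j'$, and $X_s(z)$ for $z\in\Lambda$. If $\Gamma\ne0$ then $i<n$, so that $|x-y|\ge e^{-s-i}$. As $j,j'\ge i$, Lemma \ref{covar}(ii) allows us to fix $g$, independently of $t,n,x,y,j,j'$, so that the covariance of $\Gamma$ with each of these variables has modulus at most $1/N$.

A shift of this size keeps the argument of each $\chi$ in the strip. Since $a_0\le N$, it turns $R$ into a number whose real part is at least $R/C$. Let $F(X)$ be the product of $e^{\gamma X_{s_j}(x)+\bar\gamma X_{s_{j'}}(y)}$, the cutoffs and $(1+R)^{-2}$. Then
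\begin{equation}\label{CM}
\bbE\big[e^\Gamma F(X)\big]=e^{\bbE[\Gamma^2]/2}\,\bbE\big[F(X+\bbE[\Gamma X])\big].
\end{equation}
Indeed this is the Cameron--Martin formula for real $(z_1,z_2)$, and both sides are holomorphic in the polydisc.

We take $(z_1,z_2)=(\gamma,\bar\gamma)$. Then $\Re\bbE[\Gamma^2]=(2n-j-j')\Re(\gamma^2)+O(1)$, and the shifts of $X_{s_j}(x)$ and $X_{s_{j'}}(y)$ are $O(1)$. Taking absolute values on the right of \eqref{CM} gives
\begin{equation}\label{aftershift}
|J_{j,j'}(x,y)|\lesssim e^{2ds}\,\bbE\big[P_j(x)P_{j'}(y)(1+R)^{-2}\big],
\end{equation}
where, with the cutoffs evaluated at the shifted arguments,
$$P_j:=e^{dj-\lambda(n-j)}\,e^{\alpha h_j}\,|W_nT_j|\,e^{\alpha(X_{s_j}-X_{s+j})}.$$

\subsubsection*{Step 3: Bounding the cutoffs}
By \eqref{chi}, the shifted cutoffs satisfy $|b_l|\le1$ and, for $c\in[0,N]$,
$$|b_l|\le Ce^{c(\delta n-h_l)},\qquad|1-b_l|\le Ce^{ch_l}.$$
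Since $W_n=\chi_{n+1}-\chi_n=(1-\chi_n)-(1-\chi_{n+1})$, we also have, for $c\in[-N,N]$,
\begin{equation}\label{window}
|W_n|\le Ce^{c(h_0+\eta n)}\cosh\big(N(X_s-X_{s-1})\big).
\end{equation}
Set $\Delta_j:=e^{\alpha(X_{s_j}-X_{s+j})}\cosh(N(X_s-X_{s-1}))$. We claim that
\begin{align}
P_j&\le C\Delta_j\,e^{dj+a(h_j-h_0)}\,e^{a_0h_0-\tau\eta n}&&\text{if }i=0,\label{far}\\
P_j&\le C\Delta_j\,e^{dj+a(h_j-h_i)+\frac a2(h_i-h_0)}\,e^{\frac{a_0}2h_0+\frac12(a\delta-\tau\eta)n}&&\text{if }i\ge1.\label{near}
\end{align}
For \eqref{far} with $j=0$, use \eqref{window} with $c=a_0-\alpha$, and note that $(a_0-\alpha)\eta-\lambda\le-\tau\eta$ by \eqref{param}. In all other cases we bound $e^{-\lambda(n-j)}$ by one. For \eqref{far} with $j>0$, use $|T_j|\le Ce^{(a-\alpha)h_j}$ and \eqref{window} with $c=-\tau$. For \eqref{near}, use \eqref{window} with $c=-\tau/2$, together with
$$|T_i|\le Ce^{(\alpha-\frac a2)(\delta n-h_i)},\qquad|T_j|\le|b_i||1-b_j|\le Ce^{\frac a2(\delta n-h_i)+(a-\alpha)h_j}\quad\text{for }j>i.$$

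\subsubsection*{Step 4: Conclusion}
Insert these bounds in \eqref{aftershift}, and remove all increments of the field, including those in $\Delta_j(x)\Delta_{j'}(y)$, with the real Cameron--Martin formula. This shifts $X_s$ by $O(1)$, which changes $e^{h_0}$ and $1+R$ by bounded factors. The increments in $\Delta_j$ and $\Delta_{j'}$ span a bounded range of scales, so they change the variance of the exponent by $O(1)$. Recall that $\psi(a)=2\tau^2$.

For $i=0$ we obtain
$$|J_{j,j'}(x,y)|\lesssim e^{(j+j')\psi(a)-2\tau\eta n}\,\bbE\Big[e^{2ds}e^{a_0(h_0(x)+h_0(y))}(1+R)^{-2}\Big].$$
The integral of the last expectation over $\Lambda^2$ is $\bbE[R^2(1+R)^{-2}]\le1$.

For $i\ge1$ we obtain
$$|J_{j,j'}(x,y)|\lesssim e^{(j+j'-i)\psi(a)+(a\delta-\tau\eta)n}\,\bbE\Big[e^{2ds+di}e^{\frac{a_0}2(h_0(x)+h_0(y))}(1+R)^{-2}\Big].$$
Here $|x-y|<e^{1-s-i}$. By the inequality $2uv\le u^2+v^2$, the integral of the last expectation over such pairs is at most $C\bbE[R(1+R)^{-2}]\le C$.

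In both cases the prefactor is at most $e^{(4\tau^2+a\delta-\tau\eta)n}=e^{-5\tau^2n}$. Summing over $i,j,j'\le n$ proves the lemma. \qed

\section{Proof of Propositions \ref{critical} and \ref{real}}\label{secreal}

We first treat the field $Y_t$ with an independent microscopic perturbation. This is the setting of \cite{BH1}, but we need several parameters at once, and we give a direct proof. The barrier method and the way in which the limiting constant is extracted come from the study of maxima \cite{Aid,BDZ,Mad}. The Poisson approximation is of Chen--Stein type \cite{AGG}; see \cite{Wong} for a related argument concerning the critical GMC.

\subsection{The martingale approximation}

Fix $a_1,\dots,a_m>\gc$, and set $F(v,h):=\sum_jv_je^{a_jh}$.

\begin{lemma}\label{model}
Let $\xi$ be a continuous stationary centered Gaussian field, independent of $\cF_\infty$, whose covariance function has compact support. There is a function $\Phi^\xi:\bbR_+^m\to\bbR_+$ satisfying \eqref{hom} with the following property. If $f$ is a step function with values in $\bbR_+^m$ and
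$$V_t:=e^{dt}\int F\big(f(x),Y_t(x)+\xi(e^tx)-m_t\big)\dd x,$$
then $\bbE[\Theta e^{-V_t}]\to\bbE[\Theta e^{-D(\Phi^\xi\circ f)}]$ for every bounded $\cF_\infty$-measurable $\Theta$.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{barrier} and two more large parameters $k$ and $r$. A random quantity $A$ is called \emph{negligible} if
$$\lim_{q\to\infty}\limsup_{k\to\infty}\limsup_{r\to\infty}\limsup_{t\to\infty}\bbE|A|=0.$$
Let $\nu(\dd x)$ be the measure whose total mass defines $V_t$. Let $\nu^q(\dd x):=\ind_{\{\uU_t(x)>0\}}\nu(\dd x)$, and let $V_t^q$ be its total mass. By \eqref{mom2} and Jensen's inequality with respect to $\xi$, the quantity $1\wedge(V_t-V_t^q)$ is negligible.

\smallskip
\noindent\emph{Step 1: Two moment estimates.}
With $a:=\min_ja_j$ we have
\begin{equation}\label{nubound}
\nu^q(\dd x)\le C_q\,e^{dt-aU_t(x)}\ind_{\{\uU_t(x)>0\}}\sum_je^{a_j\xi(e^tx)}\dd x.
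\end{equation}
Hence, by \eqref{ballot},
\begin{equation}\label{first}
\bbE[\nu^q(\dd x)\,|\,\cF_s]\le C_q\,e^{ds}w(t-s)(1+U_s(x))e^{-bU_s(x)}\ind_{\{\uU_s(x)>0\}}\dd x.
\end{equation}
In particular $\bbE[\nu^q(\dd x)]\le C_q\dd x$. For large $t$, \eqref{ballot} with exponent $3\gc/2<2b$ shows that the density on the right of \eqref{first} has second moment at most $C_qe^{ds}w(s)w(t-s)^2$.

If $|x-y|=e^{-s}$, the increments of $Y$ after time $s$ at $x$ and at $y$ are independent. Averaging first over $\xi$ in \eqref{nubound}, and then using Cauchy--Schwarz, we get
$$\bbE[\nu^q(\dd x)\nu^q(\dd y)]\le C_qe^{ds}w(s)w(t-s)^2\dd x\dd y.$$
Using \eqref{wbound} we obtain
\begin{align}
\bbE\iint_{ke^{-t}<|x-y|\le2e^{-r}}\nu^q(\dd x)\nu^q(\dd y)&\le C_q\big(r^{-1/2}+(\log k)^{-1/2}\big),\label{second1}\\
\bbE\iint_{|x-y|\le2e^{-r}}\bbE[\nu^q(\dd x)|\cF_r]\,\bbE[\nu^q(\dd y)|\cF_r]&\le C_qw(r).\label{second2}
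\end{align}
Both double integrals are therefore negligible.

\smallskip
\noindent\emph{Step 2: Poisson approximation.}
For $u\in[0,1]$ let $\cL(u):=\bbE[e^{-uV_t^q}|\cF_r]$, so that
\begin{equation}\label{ode0}
1-\cL(u)=\int_0^u\bbE\Big[\int e^{-u'V_t^q}\nu^q(\dd x)\ \Big|\ \cF_r\Big]\dd u'.
\end{equation}
Let $N_x:=\nu(B(x,ke^{-t}))$. Let $O_x$ be the $\nu^q$-mass of the complement of $B(x,2e^{-r})$, and $I_x$ the $\nu^q$-mass of the annulus between these two balls. We modify the right-hand side of \eqref{ode0} three times.

First we replace $V_t^q$ by $N_x+I_x+O_x$, which lies between $V_t^q$ and $V_t$. The error is at most the conditional expectation of
$$\int_0^1V_t^q\big(e^{-u'V_t^q}-e^{-u'V_t}\big)\dd u'\le1\wedge(V_t-V_t^q).$$
Next we remove $I_x$, with an error controlled by \eqref{second1}. For large $t$, conditionally on $\cF_r$, the variable $O_x$ is independent of the pair formed by $N_x$ and the density of $\nu^q$ at $x$. So the expectation factorizes. Finally we replace $\bbE[e^{-u'O_x}|\cF_r]$ by $\cL(u')$, with an error controlled by \eqref{second2}. We arrive at
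$$1-\cL(u)=\int_0^uA(u')\cL(u')\dd u'+\mathcal R(u),\qquad A(u):=\bbE\Big[\int e^{-uN_x}\nu^q(\dd x)\ \Big|\ \cF_r\Big],$$
where $\sup_u|\mathcal R(u)|$ is negligible.

The function $y=\cL+\mathcal R$ solves $y'=-Ay+A\mathcal R$ with $y(0)=1$. As $A\ge0$, this gives $|\cL(1)-e^{-\int_0^1A}|\le2\sup|\mathcal R|$. With $\varphi(n):=(1-e^{-n})/n$, we conclude that
\begin{equation}\label{poisson}
\bbE[e^{-V_t}|\cF_r]-\exp\Big(-\bbE\Big[\int\varphi(N_x)\nu^q(\dd x)\ \Big|\ \cF_r\Big]\Big)\quad\text{is negligible.}
\end{equation}

\smallskip
\noindent\emph{Step 3: Freezing the coarse field.}
Let $B_x:=B(x,ke^{-t})$. Define $N_x'$ like $N_x$, but with $f$ and $Y_{t-k}$ replaced on $B_x$ by their values at $x$. We show that $N_x$ can be replaced by $N_x'$ in \eqref{poisson}.

The points $x$ such that $f$ is not constant on $B_x$ form a set of vanishing volume. They can be ignored because $\bbE[\nu^q(\dd x)]\le C_q\dd x$. For the other points, the inequality $|\varphi(n)-\varphi(n')|\le1\wedge|\log(n/n')|$ gives
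$$|\varphi(N_x)-\varphi(N_x')|\le C\sup_{B_x}g_x,\qquad g_x(y):=1\wedge\max_{s\le t-k}|Y_s(y)-Y_s(x)|.$$
We have $g_x(x)=0$, and $|\nabla g_x(y)|\le e^{t-k}G_{t-k}(y)\ind_{\{g_x(y)<1\}}$ almost everywhere. By \eqref{morrey},
$$\sup_{B_x}g_x^{2d}\le\frac{C(ke^{-k})^{2d}}{|B_x|}\int_{B_x}G_{t-k}(y)^{2d}\ind_{\{g_x(y)<1\}}\dd y.$$
Consider the path which follows $U_\cdot(y)+1$ until time $t-k$, and has the increments of $U_\cdot(x)$ afterwards. It has law $P_{q+1}$, and it is independent of $G_{t-k}(y)$ by \eqref{grad}. On $\{g_x(y)<1\}$ it lies between $U_\cdot(x)$ and $U_\cdot(x)+2$. So \eqref{nubound} and \eqref{ballot} give
$$\bbE\int\sup_{B_x}g_x^{2d}\,\nu^q(\dd x)\le C_q(ke^{-k})^{2d}.$$
By H\"older's inequality, $\int\sup_{B_x}g_x\,\nu^q(\dd x)$ has mean at most $C_qke^{-k}$, and is thus negligible.

\smallskip
\noindent\emph{Step 4: Passing to the limit.}
By scaling and stationarity,
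$$\bbE[\varphi(N'_x)\nu^q(\dd x)|\cF_{t-k}]=e^{d(t-k)}\ind_{\{\uU_{t-k}(x)>0\}}\,\Pi_b\big(f(x),U_{t-k}(x)\big)\dd x.$$
Here, with $\zeta(y):=q-z-bk+Y_k(e^{-k}y)+\xi(y)$,
$$\Pi_b(v,z):=e^{dk}\,\bbE\Big[F(v,\zeta(0))\,\varphi\Big(\int_{B(0,k)}F(v,\zeta(y))\dd y\Big);\ \min_{s\le k}(z+bs-Y_s(0))>0\Big].$$
This function is continuous in $b$, and is at most $Ce^{-az}$ for fixed $q,k,v$. We apply \eqref{killed} between times $r$ and $t-k$. By dominated convergence, almost surely,
$$\lim_{t\to\infty}\bbE\Big[\int\varphi(N'_x)\nu^q(\dd x)\ \Big|\ \cF_r\Big]=D_r^q(\Phi_{q,k}\circ f),$$
where
\begin{align*}
D_r^q(\dd x)&:=\ind_{\{\max_{s\le r}(Y_s(x)-\gc s)<q\}}(q+\gc r-Y_r(x))e^{\gc Y_r(x)-dr}\dd x,\\
\Phi_{q,k}(v)&:=\sqrt{2/\pi}\,e^{-\gc q}\int_0^\infty\Pi_{\gc}(v,z)\,ze^{\gc z}\dd z.
\end{align*}
By Theorem \ref{known}(i), $D_r^q(\Phi_{q,k}\circ f)\to D(\Phi_{q,k}\circ f)$ as $r\to\infty$, outside an event which does not depend on $k$ and whose probability vanishes as $q\to\infty$. Hence
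\begin{equation}\label{almost}
\bbE[e^{-V_t}|\cF_r]-e^{-D(\Phi_{q,k}\circ f)}\quad\text{is negligible.}
\end{equation}

The map $\cL_0(u):=\bbE[e^{-uD(Q_0)}]$ is a homeomorphism from $[0,\infty)$ onto $(0,1]$. Take $f=v\ind_{Q_0}$ and take expectations in \eqref{almost}. As $\bbE[e^{-V_t}]$ does not depend on $(q,k)$, it converges when $t\to\infty$. The limit is positive because $V_t$ is tight, so it can be written as $\cL_0(\Phi^\xi(v))$. It follows that
$$\lim_{q\to\infty}\limsup_{k\to\infty}|\Phi_{q,k}(v)-\Phi^\xi(v)|=0.$$
The identity $\Phi_{q,k}((e^{a_ju}v_j)_j)=e^{\gc u}\Phi_{q+u,k}(v)$ now gives \eqref{hom}. A step function takes finitely many values, so $\Phi_{q,k}$ can be replaced by $\Phi^\xi$ in \eqref{almost}. This proves the lemma when $\Theta$ is $\cF_r$-measurable for some $r$. The general case follows by density in $L^1$.
\end{proof}

\subsection{The mollified star-scale invariant field}

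We prove Proposition \ref{real} for $X=Y$. Fix $n\ge1$, and let $\xi_n$ be an independent copy of $\theta_{e^{-n}}*Y$. The field $X_t$ has the law of $\theta_\gep*Y_{t-n}+\xi_n(e^{t-n}\cdot)$. The covariance function of $Y_{t-n}$ is $Ce^{t-n}$-Lipschitz. Hence the covariances of
$$X_t\qquad\text{and}\qquad Y_{t-n}+\xi_n(e^{t-n}\cdot)$$
differ by at most $Ce^{-n}$. Their covariances with $\langle Y,\rho\rangle$ converge uniformly to the same limit as $t\to\infty$. Moreover $m_t-m_{t-n}\to\gc n$.

Set $\Phi_n(v):=\Phi^{\xi_n}((e^{(d-a_j\gc)n}v_j)_j)$. We apply Lemma \ref{interpol}(i) to the field $(x,j)\mapsto a_jX_t(x)$, and then Lemma \ref{model}. This gives
$$\limsup_{t\to\infty}\Big|\bbE\Big[e^{i\langle Y,\rho\rangle-\sum_jZ_t^{a_j}(f_j)}\Big]-\bbE\Big[e^{i\langle Y,\rho\rangle-D(\Phi_n\circ f)}\Big]\Big|\le Ce^{-n}.$$
Take $\rho=0$ and $f=v\ind_{Q_0}$. As at the end of the previous proof, $\Phi_n$ converges pointwise to a finite function $\Phi$, which satisfies \eqref{hom}. It is continuous, since $\cL_0\circ\Phi$ is the limit of the Laplace transforms of a tight family.

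By Theorem \ref{known}(ii), $\mu$ is a deterministic multiple of $D$, and we absorb this factor in $\Phi$. We obtain \eqref{realconv} for $\Theta=e^{i\langle Y,\rho\rangle}$. These variables span a dense subspace of $L^1(\sigma(Y))$, and a general $\Theta$ can be replaced by $\bbE[\Theta|Y]$.

\subsection{General kernels}

For a nonnegative mollifier, set
$$\mu_t(\dd x):=\sqrt{\pi t/2}\;e^{\gc X_t(x)-d(t+\ell_\theta)}\dd x.$$
By \eqref{variance}, Proposition \ref{critical} is equivalent to the convergence in probability of $\mu_t$ to a measure $\mu$ which has full support and does not depend on the mollifier. We work in a relatively compact subdomain $\cD'$ which contains the supports of all test functions.

\subsubsection*{Smooth $L$}
By Theorem \ref{known}(iii) we may write $X=Y+W$ on $\cD'$, with $W$ continuous. Then $\theta_\gep*W\to W$ locally uniformly. So $\mu_t$ converges to $e^{\gc W}\mu^Y$, where $\mu^Y$ is the measure associated with $Y$. Remark \ref{random}, applied to $Y$ and to the functions $f_je^{a_j\theta_\gep*W}$, together with \eqref{hom}, gives \eqref{realconv} with the same $\Phi$.

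\subsubsection*{Continuous $L$}
We use Gaussian interpolation, in the spirit of \cite{JS}. Given $\delta>0$, let $\phi$ be a smooth even probability density, with support so small that $L^\delta:=L*(\phi\otimes\phi)$ is within $\delta$ of $L$ on a neighborhood of $\overline{\cD'}\times\overline{\cD'}$. The kernel $\log\frac1{|x-y|}+L^\delta(x,y)$ is positive definite. Indeed it is the sum of $K*(\phi\otimes\phi)$ and of a translation invariant kernel whose Fourier transform is $c_d|k|^{-d}(1-\hat\phi(k)^2)\ge0$. Let $X^\delta$ be a field with this covariance. Both propositions hold for $X^\delta$, with a measure $\mu^\delta$.

Let $f\in C_c(\cD')$ be nonnegative, and let $\mu'_{t'}$ be built with a second nonnegative mollifier. Expanding the square and using Lemma \ref{interpol}(i), we see that
$$\bbE\big[(e^{-\mu_t(f)}-e^{-\mu'_{t'}(f)})^2\big]$$
differs by at most $C\delta$ from the same quantity for $X^\delta$. The latter tends to zero as $t,t'\to\infty$. As $\delta$ is arbitrary, $\mu_t(f)$ converges in probability in $[0,\infty]$ to a limit $\mu(f)$ which does not depend on the mollifier. The same lemma gives
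\begin{equation}\label{mudelta}
\Big|\bbE\big[e^{i\langle X,\rho\rangle-\mu(f)}\big]-\bbE\big[e^{i\langle X^\delta,\rho\rangle-\mu^\delta(f)}\big]\Big|\le C\delta,
\end{equation}
with $C$ independent of $f$.

Taking $\rho=0$, replacing $f$ by $uf$ and letting $u\to0$, we find that $\mu(f)<\infty$ almost surely. Hence $\mu_t$ converges vaguely in probability to a locally finite measure $\mu$. By dominated convergence, \eqref{mudelta} extends to nonnegative step functions. Taking $f=u\ind_Q$ and $u\to\infty$ shows that $\mu(Q)>0$ almost surely for every dyadic cube $Q$. This proves Proposition \ref{critical}.

Finally let $\Theta=e^{i\langle X,\rho\rangle}$. When $X$ is replaced by $X^\delta$, the expectation on the left of \eqref{realconv} changes by at most $C\delta$, uniformly in large $t$, by Lemma \ref{interpol}(i). The right-hand side changes by at most $C\delta$ by \eqref{mudelta}. Letting $\delta\to0$ gives \eqref{realconv} for this $\Theta$, and the general case follows by density. \qed

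\section{Proof of Theorem \ref{nonuniv}}\label{secnonuniv}

For a positive differentiable function $Z$ of a real variable, set
$$\Ent_a(Z):=\log Z(a)-aZ'(a)/Z(a).$$
For a partition function this is the entropy of the Gibbs measure. It is unchanged when $Z(c)$ is multiplied by $e^{uc}$, for any $u\in\bbR$.

For real $c>\gc$, $S_\theta(c)$ is a positive stable variable of index $\gc/c$, so $\log S_\theta(c)$ is integrable. The function $\log S_\theta$ is convex on $(\gc,\infty)$, being a limit of convex functions. Its derivative thus lies between two integrable difference quotients. Hence
\begin{equation}\label{integrable}
\cE_\theta(a):=\Ent_a(S_\theta)\quad\text{is integrable.}
\end{equation}
We write $A\equiv B$ when $A$ has the law of $B$ plus a constant. If $A_n\equiv B$ for all $n$ and $A_n\Rightarrow A$, then $A\equiv B$.

\subsection{Mollifiers with two scales}

\begin{lemma}\label{twoscale}
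Let $\theta$ be a mollifier, $a>\gc$ and $\eta\in(\gc/a,1)$. Set $\theta^N:=(1-\eta)\theta+\eta\theta_{e^{-N}}$. Then $\cE_{\theta^N}(a)+dN\Rightarrow\cE_\theta(\eta a)$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Take $X=Y$ with the mollifier $\theta^N$. By Theorem \ref{holo} we can choose $t=t_N\uparrow\infty$, with $e^t$ an integer, such that the laws of $\Ent_a(Z_t(\ind_{Q_0}))$ and $\cE_{\theta^N}(a)$ are at L\'evy--Prokhorov distance at most $1/N$. Let $g$ be the function $g_t$ of \eqref{micro} for this mollifier. Let $\tilde X_u$, $\tilde Z_u$ and $\tilde\mu$ be the objects associated with $\tilde Y$ and $\theta$. For $c>\gc/\eta$, \eqref{micro} gives
$$A_N(c):=e^{dN-\eta cm_N}Z_t^c(\ind_{Q_0})=\tilde Z_N^{\eta c}\Big(\ind_{e^tQ_0}\,e^{c(g+(1-\eta)\tilde X_0)}\Big).$$
We must show that $\Ent_a(A_N)\Rightarrow\cE_\theta(\eta a)$.

Divide $e^tQ_0$ into unit cubes $Q_1,Q_2,\dots$, ordered so that $\bar g_l:=\sup_{Q_l}g$ is nonincreasing. Let $A_N^M$ be the contribution of the first $M$ cubes. Fix $\gc<a_1<a_2<\gc/\eta$. By Lemma \ref{regular} and \eqref{morrey}, the following are tight in $N$: the maximum $\bar g_1$, the sum $\Sigma:=\sum_le^{a_1\bar g_l}$, and the largest of the $C^{1/2}(Q_l)$ norms of $e^{a_1g/2d}$.

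Let $p:=a_2/c$, so that $p<\gc/(\eta c)<1$. By subadditivity, \eqref{mom1} and Lemma \ref{interpol}(ii),
\begin{equation}\label{tail}
\bbE\big[(A_N(c)-A_N^M(c))^p\ \big|\ g\big]\le C\sum_{l>M}e^{a_2\bar g_l}\le C\,\Sigma\,(\Sigma/M)^{(a_2-a_1)/a_1}.
\end{equation}

Now fix $M$. The pair $(\tilde X_0,\tilde X_N)$ is stationary, with range of dependence $3$. Group the first $M$ cubes into clusters by linking those at distance at most $3$. We translate the clusters by integer vectors into a box which depends only on $M$, keeping their mutual distances larger than $3$. This does not change the conditional law of $A_N^M$ given $g$.

Extend the translated function $e^g$ by zero. By Arzel\`a--Ascoli, along a subsequence it converges in law, for the uniform norm, to a function $e^{g_\infty}$ which is uniformly continuous on each unit cube. This limit is almost surely not identically zero, since $\bar g_1$ is tight. These functions are independent of $\tilde Y$, so by Skorokhod's theorem we may assume that the convergence is almost sure. Remark \ref{random} and \eqref{hom} then give, for finite dimensional marginals in $c$,
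$$A_N^M(c)\Rightarrow T_M^{\eta c/\gc}S_\theta(\eta c),\qquad T_M:=\tilde\mu\Big(e^{\gc(g_\infty+(1-\eta)\tilde X_0)/\eta}\Big)\in(0,\infty),$$
with $S_\theta$ independent of $T_M$. By diagonal extraction this holds for all $M$ along one subsequence.

We have $A_N^M\ge A_N^1$, and the limit of $A_N^1$ is positive. So \eqref{tail} shows that $A_N(c)/A_N^M(c)\to1$ in probability when $N\to\infty$ and then $M\to\infty$. Consequently, for finite dimensional marginals,
$$\log A_N(c)-\frac ca\log A_N(a)\ \Rightarrow\ \log S_\theta(\eta c)-\frac ca\log S_\theta(\eta a).$$
The variable $T_M$ has cancelled, so the convergence holds along the whole sequence. Both sides are convex and differentiable in $c$. Hence their derivatives at $c=a$ converge in law. Multiplying by $-a$ gives the result.
\end{proof}

\subsection{Conclusion}

\subsubsection*{Step 1: The entropy depends on the mollifier}
Fix $a>\gc$. Suppose that $\cE_\theta(a)\equiv\cE_{\theta'}(a)$ for all nonnegative mollifiers $\theta,\theta'$. Fix such a $\theta$ and let $\cE:=\cE_\theta(a)$. By Lemma \ref{twoscale}, $\cE_\theta(c)\equiv\cE$ for every $c\in(\gc,a)$. By \eqref{stable}, $\cE_\theta(c)$ has the law of
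$$\Ent_c(S_1+S_2)=\sum_{l=1}^2\pi_l\big(\Ent_c(S_l)-\log\pi_l\big),\qquad\pi_l:=\frac{S_l(c)}{S_1(c)+S_2(c)}.$$
As $\pi_1+\pi_2=1$, the additive constants cancel. So $\cE$ has the law of $\sum_l\pi_l(\cE_l-\log\pi_l)$, where $\cE_1,\cE_2$ are independent copies of $\cE$, possibly correlated with the $\pi_l$.

A constant multiple of $S_l(c)$ has Laplace transform $\exp(-v^{\gc/c})$. Hence $\pi_l\to1/2$ in probability as $c\downarrow\gc$, and we obtain
$$\cE\stackrel{\mathrm{law}}{=}\tfrac12(\cE_1+\cE_2)+\log2.$$
Taking expectations, which \eqref{integrable} allows, gives a contradiction. There are therefore nonnegative mollifiers $\theta,\theta'$ with $\cE_\theta(a)\not\equiv\cE_{\theta'}(a)$.

\subsubsection*{Step 2: The phase determines the entropy}
Suppose that for this pair $S_{\theta'}(\gamma_n)$ has the law of $c_nS_\theta(\gamma_n)$, along a sequence $\gamma_n=a+i\beta_n$ with $0\ne\beta_n\to0$. Necessarily $c_n\neq0$. The map $\omega_n(z):=z|z|^{-\gamma_n/a}$ is multiplicative and takes values in the unit circle. A first order expansion of $\log S_\theta$ at $a$ gives, almost surely,
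$$\zeta_n^\theta:=\frac{\omega_n(S_\theta(\gamma_n))-1}{\beta_n}\longrightarrow-\frac ia\,\cE_\theta(a),$$
and likewise for $\theta'$. By assumption $\zeta_n^{\theta'}$ has the law of $(\omega_n(c_n)-1)/\beta_n+\omega_n(c_n)\zeta_n^\theta$. By tightness, the first term is bounded. So $\omega_n(c_n)\to1$, and passing to a subsequence we get $\cE_\theta(a)\equiv\cE_{\theta'}(a)$. This contradicts Step 1 and proves the theorem. \qed

\appendix

\section{Technical results}\label{apptools}

\subsection{Covariance estimates}

\begin{lemma}\label{covar}
Let $x,y\in\Lambda$ and $s,u,u'\ge t_0$.
\begin{itemize}
\item[(i)] We have $\big|\bbE[X_s(x)X_u(y)]-\min(s,u,\log\frac1{|x-y|})\big|\le C$.
\item[(ii)] For every $\delta>0$ there is $g$, independent of $x,y,s,u,u'$, such that if $u,u'\ge g+\big(s\wedge\log\frac1{|x-y|}\big)_+$ then
$$\big|\bbE[(X_u(x)-X_{u'}(x))X_s(y)]\big|\le\delta.$$
\end{itemize}
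\end{lemma}

\begin{proof}
By scaling from $r=1$, the function $l_r:=\theta_r*\log\frac1{|\cdot|}$ satisfies
$$|l_r(z)+\log(r\vee|z|)|\le C,\qquad|\nabla l_r(z)|\le C/(r\vee|z|).$$
Together with the local boundedness of $L$, this gives (i). In (ii), the gradient bound with $r=e^{-s}$ shows that the logarithm contributes $O(e^{-g})$. The contribution of $L$ is at most a constant times its modulus of continuity at scale $2e^{-g}$, on a compact neighborhood of $\Lambda^2$.
\end{proof}

\subsection{Gaussian interpolation}

The following is a form of Kahane's comparison argument \cite{Kah}. What matters for us is that the bounds do not depend on the measure $\nu$.

\begin{lemma}\label{interpol}
Let $\nu$ be a finite positive measure on a compact metric space. Let $(V,N)$ and $(V',N')$ be centered Gaussian, where $V,V'$ are continuous fields on this space and $N,N'$ are real variables. Assume that their covariances differ by at most $\delta$ everywhere. Then
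\begin{itemize}
\item[(i)] $\big|\bbE[e^{iN-\nu(e^V)}]-\bbE[e^{iN'-\nu(e^{V'})}]\big|\le\delta$;
\item[(ii)] $\bbE[\nu(e^V)^p]\le e^{\delta/2}\,\bbE[\nu(e^{V'})^p]$ for $p\in(0,1)$.
\end{itemize}
\end{lemma}

\begin{proof}
By approximation we may assume that $\nu$ has finite support. Take the two vectors independent, and evaluate the functional $F$ under consideration at $\sqrt u\,(V,N)+\sqrt{1-u}\,(V',N')$. By Gaussian integration by parts,
$$\Big|\frac{\dd}{\dd u}\bbE[F]\Big|\le\frac\delta2\,\bbE\sum_{k,l}|\partial_k\partial_lF|.$$
Let $I$ be the $\nu$-integral of the exponential of the interpolated field. In case (i) the sum is at most $(1+3I+I^2)e^{-I}\le2$. In case (ii) it is at most $p(2-p)I^p\le I^p$, and Gr\"onwall's lemma concludes.
\end{proof}

\subsection{Morrey's inequality}

Let $B$ be a ball or a cube of diameter $r$, and let $g$ be Lipschitz on $B$. For $x,y\in B$,
\begin{equation}\label{morrey}
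|g(x)-g(y)|^{2d}\le C\,\frac{|x-y|^d}{r^d|B|}\int_B|r\nabla g|^{2d},\qquad
\sup_B|g|^{2d}\le\frac C{|B|}\int_B\big(|g|^{2d}+|r\nabla g|^{2d}\big).
\end{equation}

\section{Proof of Lemma \ref{moments}}\label{appmom}

Bounds of this kind are standard in the frozen phase, see for instance \cite{MRV16}. We give a short proof by a renewal inequality, which yields both statements at once.

By subadditivity and stationarity we may take $\Lambda=[0,1]^d$. By Jensen's inequality we may assume that $c:=ap\in(\frac23\gc,\gc)$. Let $I_t$ and $I_t^q$ be the quantities raised to the power $p$ in \eqref{mom1} and \eqref{mom2}. Let $u_t:=\sup_{s\le t}\bbE[I_s^p]$, which is finite. We take $t$ so large that $b\ge(c+\gc)/2$.

If $\uU_t(x)\le0$, then the event
$$A_s(x):=\{\uU_{s-1}(x)>0,\ \uU_s(x)\le0\}$$
occurs for some $s\in(0,t]$ such that $t-s$ is an integer. Here $q>0$, and $s-1$ is read as $0$ when $s<1$. For each such $s$, cover $\Lambda$ by at most $Ce^{ds}$ cubes $B$ of side $e^{-s}$. We have
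$$Y_t-m_t=(q-U_s)+(Y_t-Y_s-m_{t-s})+\gc^{-1}\log w(t-s).$$
So the contribution of $(s,B)$ to $I^q_t$ is at most
$$e^{aq}\,w(t-s)^{a/\gc}\,\sup_B\big(\ind_{A_s}e^{-aU_s}\big)$$
times an independent copy of $I_{t-s}$. By subadditivity,
\begin{equation}\label{renew}
\bbE[(I_t^q)^p]\le Ce^{cq}u_t\sum_sw(t-s)^{c/\gc}\,e^{ds}\,\bbE\Big[\sup_B\ind_{A_s}e^{-cU_s}\Big].
\end{equation}

To bound the supremum, let $\phi(z):=(1\wedge(1+z))_+$ and
$$g:=\phi(\uU_{s-1})\,\phi(-\uU_s)\,e^{-cU_s/2d}.$$
This is a Lipschitz function on $B$, with $g^{2d}\ge\ind_{A_s}e^{-cU_s}$. Almost everywhere,
$$g+e^{-s}|\nabla g|\le C(1+G_s)\,\ind_{\{\uU_{s-1}>-1,\ \uU_s<1\}}\,e^{-cU_s/2d}.$$
By \eqref{morrey} and \eqref{grad},
$$\bbE\Big[\sup_B\ind_{A_s}e^{-cU_s}\Big]\le CE_q\big[e^{-cU_s};\ \uU_{s-1}>-1,\ \uU_s<1\big].$$
The event on the right allows a visit below level $1$ at any time before $s$, which is too generous. We therefore apply the same argument with $\uU_s$ replaced by $\min_{[s-1,s]}U$ in the definition of $g$. This is legitimate, because $\min_{[s-1,s]}U\le0$ on $A_s$ and the gradient bound is the same. It gives
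$$\bbE\Big[\sup_B\ind_{A_s}e^{-cU_s}\Big]\le CE_q\Big[e^{-cU_s};\ \uU_{s-1}>-1,\ \min_{[s-1,s]}U<1\Big].$$
By Cauchy--Schwarz and the Gaussian tail of the minimum, $E_z[e^{-cU_u};\uU_u<1]\le Ce^{-az}$ for $u\le1$ and $z>-1$. The Markov property at time $s-1$ and \eqref{ballot} with $y=q+1$ now yield
$$e^{ds}\,\bbE\Big[\sup_B\ind_{A_s}e^{-cU_s}\Big]\le Cw(s)(1+q)e^{-bq}.$$

We have $w(s)\le w(s)^{c/\gc}$. By \eqref{wbound}, the sum $\sum_s(w(s)w(t-s))^{c/\gc}$ is bounded, because $3c/(2\gc)>1$. So \eqref{renew} becomes
\begin{equation}\label{renew2}
\bbE[(I_t^q)^p]\le C(1+q)e^{-(\gc-c)q/2}\,u_t,
\end{equation}
with $C$ independent of $q$ and $t$. On the other hand, $\bbE[I_t-I_t^q]\le C_q$ by \eqref{ballot}. Fix $q$ so that the prefactor in \eqref{renew2} is at most $1/2$. Then $\bbE[I_t^p]\le C+u_t/2$ for all large $t$, so $u_t$ is bounded. This is \eqref{mom1}, and \eqref{mom2} then follows from \eqref{renew2}. \qed

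\begin{thebibliography}{99}

\bibitem{Aco} J. Acosta, \emph{Tightness of the recentered maximum of log-correlated Gaussian fields}, Electron. J. Probab. 19 (2014).

\bibitem{Aid} E. A\"id\'ekon, \emph{Convergence in law of the minimum of a branching random walk}, Ann. Probab. 41 (2013).

\bibitem{AGG} R. Arratia, L. Goldstein and L. Gordon, \emph{Two moments suffice for Poisson approximations: the Chen--Stein method}, Ann. Probab. 17 (1989).

\bibitem{Ber} N. Berestycki, \emph{An elementary approach to Gaussian multiplicative chaos}, Electron. Commun. Probab. 22 (2017).

\bibitem{BH1} F. Bertacco and M. Hairer, \emph{How does the supercritical GMC converge?}, arXiv:2504.06956.

\bibitem{BH2} F. Bertacco and M. Hairer, \emph{Uniqueness of supercritical Gaussian multiplicative chaos}, arXiv:2504.07552.

\bibitem{Big} J. D. Biggins, \emph{Uniform convergence of martingales in the branching random walk}, Ann. Probab. 20 (1992).

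\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni, \emph{Convergence in law of the maximum of the two-dimensional discrete Gaussian free field}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{DES} B. Derrida, M. R. Evans and E. R. Speer, \emph{Mean field theory of directed polymers with random complex weights}, Comm. Math. Phys. 156 (1993).

\bibitem{DRSV1} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, \emph{Critical Gaussian multiplicative chaos: convergence of the derivative martingale}, Ann. Probab. 42 (2014).

\bibitem{DRSV2} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, \emph{Renormalization of critical Gaussian multiplicative chaos and KPZ relation}, Comm. Math. Phys. 330 (2014).

\bibitem{HK} L. Hartung and A. Klimovsky, \emph{The glassy phase of the complex branching Brownian motion energy model}, Electron. Commun. Probab. 20 (2015).

\bibitem{IKM} A. Iksanov, K. Kolesko and M. Meiners, \emph{Fluctuations of Biggins' martingales at complex parameters}, arXiv:1806.09943.

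\bibitem{JS} J. Junnila and E. Saksman, \emph{Uniqueness of critical Gaussian chaos}, Electron. J. Probab. 22 (2017).

\bibitem{JSW} J. Junnila, E. Saksman and C. Webb, \emph{Decompositions of log-correlated fields with applications}, Ann. Appl. Probab. 29 (2019).

\bibitem{KK} Z. Kabluchko and A. Klimovsky, \emph{Complex random energy model: zeros and fluctuations}, Probab. Theory Related Fields 158 (2014).

\bibitem{Kah} J.-P. Kahane, \emph{Sur le chaos multiplicatif}, Ann. Sci. Math. Qu\'ebec 9 (1985).

\bibitem{L1} H. Lacoin, \emph{A universality result for subcritical complex Gaussian multiplicative chaos}, Ann. Appl. Probab. 32 (2022).

\bibitem{L3} H. Lacoin, \emph{Convergence in law for complex Gaussian multiplicative chaos in phase III}, Ann. Probab. 50 (2022).

\bibitem{Lcrit} H. Lacoin, \emph{Critical Gaussian multiplicative chaos revisited}, arXiv:2209.06683.

\bibitem{Lb} H. Lacoin, \emph{Convergence for complex Gaussian multiplicative chaos on phase boundaries}, arXiv:2301.05274.

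\bibitem{LRV} H. Lacoin, R. Rhodes and V. Vargas, \emph{Complex Gaussian multiplicative chaos}, Comm. Math. Phys. 337 (2015).

\bibitem{Mad} T. Madaule, \emph{Maximum of a log-correlated Gaussian field}, Ann. Inst. Henri Poincar\'e Probab. Stat. 51 (2015).

\bibitem{MRV15} T. Madaule, R. Rhodes and V. Vargas, \emph{The glassy phase of complex branching Brownian motion}, Comm. Math. Phys. 334 (2015).

\bibitem{MRV16} T. Madaule, R. Rhodes and V. Vargas, \emph{Glassy phase and freezing of log-correlated Gaussian potentials}, Ann. Appl. Probab. 26 (2016).

\bibitem{Sato} K. Sato, \emph{L\'evy processes and infinitely divisible distributions}, Cambridge University Press, 1999.

\bibitem{Wong} M. D. Wong, \emph{Power variations of critical Gaussian multiplicative chaos and their spectral applications}, arXiv:2609.35681.

\end{thebibliography}

\end{document}
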